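\documentclass[11pt,a4paper]{article}
\usepackage{latexsym}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{{\cal D}}

\title{{\bf Colouring Berge graphs by means of heaviest cliques}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a combinatorial algorithm that colours optimally every Berge
graph on $n$ vertices in time $n^{O(\log n)}$.  It runs in polynomial
time on Berge graphs with no antihole, on Berge graphs with no wheel,
and on all bull-reducible Berge graphs.  It also solves the weighted
colouring, clique, stable set and clique cover problems.  The
algorithm handles only induced subgraphs and integer weights on
vertices, and makes no use of the theta function.
\end{abstract}

\section{Introduction}

A \emph{hole} is an induced cycle on five or more vertices, and an
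\emph{antihole} is the complement of a hole.  A graph is \emph{Berge}
when all its holes and antiholes have an even number of vertices.  By
the theorem of Chudnovsky, Robertson, Seymour and Thomas~\cite{CRST},
these are exactly the \emph{perfect} graphs, those in which the
chromatic number and the clique number agree on all induced subgraphs.
Gr\"otschel, Lov\'asz and Schrijver~\cite{GLS} colour them in
polynomial time by computing the theta function with the ellipsoid
method.  It has been asked ever since whether this can be done by
working on the graph itself.

Such algorithms are known for several subclasses.  Among them are the
weakly chordal graphs~\cite{HHM}, the Berge graphs with no antihole
and no prism~\cite{MT}, the square-free Berge graphs~\cite{CLMTV}, the
bull-free Berge graphs~\cite{FM}, and the Berge graphs with no
balanced skew partition~\cite{CTTV}.  Here a \emph{bull} is a triangle
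with pendant edges at two of its vertices, and a graph is
\emph{bull-reducible} when its induced bulls are pairwise disjoint.
De Figueiredo, Maffray and Villela Maciel~\cite{FMV} colour the Berge
graphs that are bull-reducible and have no antihole.  We will see that
either one of their two hypotheses is enough.  For an arbitrary Berge
graph with $n$ vertices and clique number $\omega$, the algorithm of
Chudnovsky, Lagoutte, Seymour and Spirkl~\cite{CLSS} takes time
$O(n^{(\omega+1)^2})$.  Less is known about stable sets in sparse
graphs: the combinatorial algorithm of~\cite{ACDV} for Berge graphs of
bounded degree requires that squares and prisms be excluded.

Recently Ahmadi, Kothari and Tang~\cite{AKT} coloured all perfect
graphs in polynomial time by counting weighted walks.  As they
explain, their method is an approximate solution of a semidefinite
program associated with the theta function, and the word
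``combinatorial'' has no agreed definition.  We use it here for
algorithms that handle induced subgraphs and integer weights on
vertices, and rely neither on a semidefinite relaxation nor on the
ellipsoid method or an interior point method.

A \emph{weight function} $w$ gives a non-negative integer to each
vertex.  We write $w(X)$ for the total weight of a set $X$, and
$\one_X$ for its incidence vector.  The weights of a heaviest clique
and of a heaviest stable set are denoted by $\omega(w)$ and
$\alpha(w)$.  A \emph{colouring} of $w$ is an expression
$w=\sum_i\lambda_i\one_{S_i}$, where the $S_i$ are stable sets and the
$\lambda_i$ are positive integers; its \emph{cost} is
$\sum_i\lambda_i$.  A \emph{clique cover} is defined in the same way
with cliques.  To \emph{solve} $(G,w)$ is to find a heaviest clique, a
heaviest stable set, a cheapest colouring and a cheapest clique cover.
Throughout, $n$ is the number of vertices and $b$ is the number of
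binary digits of $w(V(G))$.  Ordinary colouring is the case $w\equiv1$.

A \emph{$k$-wheel} consists of a hole and a clique of size $k$, with
all edges between them.  A $0$-wheel is thus a hole, and a $1$-wheel
is called a \emph{wheel}.  Containment always refers to induced
subgraphs.

\begin{theorem}\label{main}
There is a combinatorial algorithm that solves $(G,w)$ for every Berge
graph $G$ in time $(n+b)^{O(\log n)}$.  Its running time is polynomial
on each of the following classes:
\begin{enumerate}
\item[(a)] Berge graphs with no antihole, and Berge graphs with no hole;
\item[(b)] Berge graphs with no $k$-wheel, and their complements, for
any fixed $k$;
\item[(c)] bull-reducible Berge graphs.
\end{enumerate}
\end{theorem}

The graphs of~\cite{HHM,MT,CLMTV,FMV} have no antihole, so they are
all covered by~(a).  Part~(b) covers claw-free and diamond-free Berge
graphs, and those of bounded degree or bounded clique number.  In
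terms of the clique number, our exponent is
$O(\min\{\omega,\log n\})$.  We fall short of a polynomial bound for
all Berge graphs, and in general our algorithm is slower than those
of~\cite{GLS,AKT}.

The exponent is governed by one parameter.  A set $X$ with
$2\le|X|<n$ is \emph{homogeneous} if each vertex outside $X$ is
adjacent to all of $X$ or to none of it.  A graph with no such set is
\emph{prime}.  For a vertex $v$ of a graph $H$, let $N_H(v)$ be its
set of neighbours, and let $M_H(v)=V(H)-N_H(v)-\{v\}$.  Let $\D_0$ be
the class of Berge graphs that have no hole or have no antihole.  For
$d\ge1$, a Berge graph is in $\D_d$ if each of its prime induced
subgraphs $H$ satisfies:
\begin{equation}\label{def}
\mbox{for every $v\in V(H)$, one of $H[N_H(v)]$, $H[M_H(v)]$ is in
$\D_{d-1}$.}
\end{equation}
The \emph{depth} of $G$ is the least $d$ such that $G\in\D_d$.

\begin{theorem}\label{depth}
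There is a combinatorial algorithm that solves $(G,w)$ for every Berge
graph $G$ in time $(n+b)^{O(d+1)}$, where $d$ is the depth of $G$.
\end{theorem}

The usual combinatorial reduction of colouring to other problems
(see~\cite{GLS,AKT}) needs both heaviest cliques and heaviest stable
sets.  In a class that is not self-complementary, often only one of
the two is available.  The next theorem removes this difficulty.

\begin{theorem}\label{one}
There is a polynomial $p$ with the following property.  Let $G$ be a
perfect graph, given with a procedure that returns a heaviest clique
of $G$ for any weight function.  Then $(G,w)$ can be solved
combinatorially with at most $p(n+b)$ calls to the procedure and at
most $p(n+b)$ further steps.  Each weight function passed to the
procedure has total weight at most $\max\{w(V(G)),\,p(n+b)\}$.
\end{theorem}

The procedure that we start from is due to Abrishami, Chudnovsky,
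Pilipczuk, Rz\k{a}\.zewski and Thomass\'e.

\begin{lemma}[\cite{ACPRT}]\label{acprt}
There is a combinatorial polynomial-time algorithm that finds a
heaviest stable set in any graph with no hole.
\end{lemma}

\begin{lemma}\label{bounds}
Let $G$ be a Berge graph, and let $k\ge1$.
\begin{enumerate}
\item[(i)] If some set of fewer than $2^d$ vertices meets every hole
of $G$, or meets every antihole of $G$, then $G\in\D_d$.
\item[(ii)] If, for every prime induced subgraph $H$ of $G$, one of
$H,\overline H$ has no $k$-wheel, then $G\in\D_k$.
\item[(iii)] If $G$ is bull-reducible, then $G\in\D_1$.
\item[(iv)] Let $F$ be obtained from $P_4$ by adding $k$ vertices in
succession, each adjacent to all or to none of the earlier vertices.
If $G$ does not contain $F$, then $G\in\D_k$.
\end{enumerate}
\end{lemma}

Section~\ref{s:lem} contains the proof of Lemma~\ref{bounds}.
Theorems~\ref{depth} and~\ref{one} are established in
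Sections~\ref{s:tok} and~\ref{s:col}.  Granting them, the main theorem
follows at once.

\medskip

\emph{Proof of Theorem~\ref{main}.}  Use the algorithm of
Theorem~\ref{depth}.  Any $n-1$ vertices meet all the holes, so the
depth is at most $\lceil\log_2n\rceil$ by Lemma~\ref{bounds}(i).  The
depth is $0$ in case~(a).  By Lemma~\ref{bounds}(ii) and~(iii), it is
at most $k$ in case~(b) and at most $1$ in case~(c).  $\Box$

\medskip

Several of the ideas that we combine are classical.  With the
ellipsoid method allowed, the equivalence behind Theorem~\ref{one} is
due to Gr\"otschel, Lov\'asz and Schrijver, and the dimension argument
in Lemma~\ref{peel} is theirs~\cite{GLS}.  The process in
Lemma~\ref{tokens} is the maximum-weight scheduling rule of Tassiulas
and Ephremides~\cite{TE}, with its usual quadratic potential.
Multiplicative weights have been used in a similar way to approximate
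fractional parameters; see for instance~\cite{Ngu}.  Splitting the
vertices according to whether their neighbourhood or their
non-neighbourhood is simpler goes back to Yannakakis~\cite{Yan}, and
large weights are treated by bit scaling, as in~\cite{Gab}.

\section{Some lemmas}
\label{s:lem}

We use perfection in the following form.

\begin{lemma}[\cite{Lov}]\label{lov}
The complement of a perfect graph is perfect.  In a perfect graph, a
cheapest colouring of any weight function $w$ has cost $\omega(w)$,
and a cheapest clique cover has cost $\alpha(w)$.
\end{lemma}

A clique and a stable set share at most one vertex.  Hence every
heaviest clique meets every set of a cheapest colouring, and every
heaviest stable set meets every set of a cheapest clique cover.

By its definition, $\D_d$ is closed under taking induced subgraphs,
and this implies $\D_d\subseteq\D_{d+1}$.  Complementation preserves
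primality and exchanges $N_H(v)$ with $M_H(v)$.  So, by induction on
$d$, each class $\D_d$ is also closed under complementation.

\medskip

\emph{Proof of Lemma~\ref{bounds}.}  For~(i), we may assume by
complementation that a set $Z$ with $|Z|<2^d$ meets every hole.  If
$d=0$, then $G$ has no hole.  Let $d\ge1$, let $H$ be an induced
subgraph of $G$, and let $v\in V(H)$.  One of $N_H(v),M_H(v)$ contains
fewer than $2^{d-1}$ vertices of $Z$.  By induction it induces a
member of $\D_{d-1}$, so~(\ref{def}) holds.

For~(ii), note that if a graph has no $j$-wheel, where $j\ge1$, then
no neighbourhood in it contains a $(j-1)$-wheel.  By induction, a
Berge graph with no $j$-wheel is therefore in $\D_j$, for all $j\ge0$.
Now let $H$ be a prime induced subgraph of $G$.  One of
$H,\overline H$ is in $\D_k$, so both are.  Since $H$ is prime, it
satisfies~(\ref{def}) with $d=k$.

For~(iii), we use the fact that a bull-reducible $C_5$-free graph with
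a wheel whose hole is even is never prime (\cite{EFKR}; see
also~\cite[Lemma~1]{FMV}).  Induced subgraphs of $G$ are
bull-reducible and Berge, so the prime ones have no wheel.  Thus~(ii)
applies with $k=1$.

For~(iv), we use induction on $k$, starting from $k=0$, where a
$P_4$-free graph has no hole.  Let $f$ be the last vertex added to
$F$, let $H$ be an induced subgraph of $G$, and let $v\in V(H)$.  If
$f$ is adjacent to all of $F-f$, then $N_H(v)$ does not contain $F-f$.
If $f$ is isolated, then $M_H(v)$ does not contain $F-f$.  In both
cases~(\ref{def}) holds with $d=k$.  $\Box$

\medskip

Suppose that $X$ is a homogeneous set of $G$, and pick $x\in X$.  We
split $G$ into $G[X]$ and $G-(X-\{x\})$, and continue with both graphs
until only prime graphs remain.  We call these the \emph{factors} of
$G$.  The orders $n_1,n_2\ge2$ of the two graphs satisfy
$(n_1-1)+(n_2-1)=n-1$, so there are at most $n$ factors.  They can be
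found in polynomial time: to look for a homogeneous set that contains
two given vertices, keep adding to them any vertex that has both a
neighbour and a non-neighbour in the current set.

\begin{lemma}\label{rec}
One can decide in time $n^{O(d+1)}$ whether a Berge graph is in $\D_d$.
\end{lemma}
\emph{Proof.}  A graph has a hole if and only if it has an induced
path $u$-$v$-$y$-$z$ such that $u$ and $z$ remain connected when all
neighbours of $v$ or $y$, other than $u$ and $z$, are deleted.
Testing this in $G$ and in $\overline G$ settles the case $d=0$.

Let $d\ge1$.  A prime induced subgraph of $G$ either lies inside a
given homogeneous set or has at most one vertex in it.  It follows
that it is isomorphic to an induced subgraph of a factor.
Property~(\ref{def}) passes to induced subgraphs.  So $G\in\D_d$ if
and only if all factors satisfy~(\ref{def}), and this takes at most
$2n^2$ tests for membership in $\D_{d-1}$.  $\Box$

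\section{From cliques to stable sets}
\label{s:tok}

In this section $G$ is a perfect graph with vertex set $V$, and a
procedure for heaviest cliques of $G$ is given.  Vertices of weight
zero are always discarded from the sets that a procedure returns.

\begin{lemma}\label{tokens}
For any weight function $c$, one can find a heaviest stable set in
such a way that the number of calls, the number of other steps and all
the integers used are bounded by a polynomial in $n+c(V)$.
\end{lemma}
\emph{Proof.}  We may assume that $c\ne0$.  Let $k$ be an integer with
$\max_v c(v)\le k\le c(V)$.  We first show how to decide whether
$\alpha(c)\le k$.

Each vertex $v$ holds a pile of $x(v)$ tokens, and all piles are empty
at the start.  We play $t=n^2k^2+1$ rounds, each made of three moves.
\begin{itemize}
\item Find a heaviest clique $K$ for the weight function $x$.
\item Add $c(v)$ tokens to the pile of every vertex $v$.
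\item Remove $k$ tokens from each pile in $K$, or empty that pile if
it has fewer than $k$ tokens.
\end{itemize}
Thus a round replaces $x$ by $x'=\max\{0,\,x+c-k\one_K\}$.  We claim
that:
\begin{equation}\label{big}
\mbox{\it If $\alpha(c)>k$, then at least $t$ tokens remain at the end.}
\end{equation}
Indeed, let $S$ be a stable set with $c(S)\ge k+1$.  In each round the
piles of $S$ receive at least $k+1$ tokens.  They lose at most $k$,
because $|S\cap K|\le1$.  This proves~(\ref{big}).  Next we claim that:
\begin{equation}\label{small}
\mbox{\it If $\alpha(c)\le k$, then fewer than $t$ tokens remain at
the end.}
\end{equation}
By Lemma~\ref{lov}, $c$ is a sum of at most $k$ incidence vectors of
cliques.  At the start of a round each of these cliques holds at most
$x(K)$ tokens, so $\sum_v c(v)x(v)\le k\,x(K)$.  All entries of
$c-k\one_K$ lie between $-k$ and $k$.  Consequently
\begin{align*}
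\sum_v x'(v)^2
&\le \sum_v\bigl(x(v)+c(v)-k\one_K(v)\bigr)^2\\
&\le \sum_v x(v)^2+2\Bigl(\sum_v c(v)x(v)-k\,x(K)\Bigr)+nk^2\\
&\le \sum_v x(v)^2+nk^2 .
\end{align*}
After $t$ rounds, the Cauchy--Schwarz inequality gives
\[
x(V)^2\le n\sum_v x(v)^2\le n^2k^2t<t^2 .
\]
This proves~(\ref{small}).

By~(\ref{big}) and~(\ref{small}), counting the remaining tokens
decides whether $\alpha(c)\le k$.  Trying all values of $k$ yields
$\alpha(c)$ exactly.  There are never more than $t\,c(V)$ tokens.

To obtain a stable set, examine the vertices in turn, and lower the
weight of the current vertex to zero if this leaves the value of
$\alpha$ unchanged.  Let $c'$ be the final weight function, $U$ its
support, and $S\subseteq U$ a heaviest stable set for $c'$.  If some
$v\in U$ were outside $S$, then $S$ would show that the weight of $v$
could have been lowered when $v$ was examined.  So $U=S$.  Thus $U$ is
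stable, and $c(U)=c'(U)=\alpha(c)$.  $\Box$

\section{A colouring algorithm}
\label{s:col}

We now remove stable sets from the graph one at a time.  It is
important that the stable set problems that arise have small weights,
whatever the size of $w$.

\begin{lemma}\label{peel}
Let $G$ be perfect.  A cheapest colouring of $w$, with at most $n^2$
stable sets, can be found in time polynomial in $n+b$, together with
$O(n^3)$ computations of heaviest cliques for weight functions
$w'\le w$ and $O(n^3)$ computations of heaviest stable sets for weight
functions with values at most $n$.
\end{lemma}
\emph{Proof.}  Suppose that $w\ne0$.  Call a clique \emph{tight} if it
lies in the support of $w$ and has weight $\omega(w)$.  We first
observe that:
\begin{equation}\label{span}
\begin{minipage}{0.85\linewidth}\it
If $K,K_1,\ldots,K_r$ are tight, and a stable set $S$ meets every
$K_i$ but not $K$, then $\one_K$ is not in the linear span of
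$\one_{K_1},\ldots,\one_{K_r}$.
\end{minipage}
\end{equation}
For suppose that $\one_K=\sum_i a_i\one_{K_i}$.  The scalar product
with $w$ gives $\sum_i a_i=1$, while the scalar product with $\one_S$
gives $\sum_i a_i=0$.  So~(\ref{span}) holds.

We look for a stable set in the support of $w$ that meets all tight
cliques.  We keep a list $K_1,\ldots,K_r$ of tight cliques with
linearly independent incidence vectors, so that $r\le n$.  At first
$r=1$.  Compute a heaviest stable set $S$ for $\sum_i\one_{K_i}$.  Any
set of a cheapest colouring of $w$ meets all the $K_i$, so $S$ does
too.  Then compute a heaviest clique $K$ for the function obtained
from $w$ by giving weight zero to $S$.  If $w(K)=\omega(w)$, add $K$
to the list, as~(\ref{span}) allows, and repeat.  After at most $n$
attempts we have $w(K)<\omega(w)$, and then $S$ meets every tight
clique.

With these final sets $S$ and $K$, put
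\[
\lambda=\min\Bigl\{\omega(w)-w(K),\ \min_{v\in S}w(v)\Bigr\},
\qquad w^*=w-\lambda\one_S .
\]
Then $\lambda\ge1$ and $w^*\ge0$.  The cliques that meet $S$, among
them the tight ones, lose weight $\lambda$.  Every other clique has
weight at most $w(K)\le\omega(w)-\lambda$.  Hence
$\omega(w^*)=\omega(w)-\lambda$.  We output $S$ with coefficient
$\lambda$ and continue with $w^*$.  When the weight function vanishes,
we have a colouring whose cost is the original value of $\omega(w)$.

It remains to count the sets.  Suppose that $w^*$ has the same support
as $w$.  Then $\lambda=\omega(w)-w(K)$.  All tight cliques remain
tight for $w^*$, and $K$ becomes tight.  By~(\ref{span}) applied to
$w^*$, the span of the tight cliques gains a dimension.  So at most
$n$ sets are output for any one support.  Since the support shrinks at
most $n$ times, at most $n^2$ sets are output in all.  $\Box$

\medskip

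Lemmas~\ref{acprt}, \ref{tokens} and~\ref{peel} already give a
polynomial-time algorithm for the weighted colouring of Berge graphs
with no antihole.  For the recursion on the depth we also need
heaviest stable sets when the weights are large.

\subsection*{The weighted case}

\emph{Proof of Theorem~\ref{one}.}  One call gives a heaviest clique,
and Lemmas~\ref{tokens} and~\ref{peel} give a cheapest colouring.  If
Lemma~\ref{peel} is applied to $\overline G$ and a weight function
$c$, it asks for heaviest stable sets of $G$ for functions $c'\le c$,
and for heaviest cliques of $G$ with weights at most $n$.  Together
with Lemma~\ref{tokens}, this shows:
\begin{equation}\label{cover}
\begin{minipage}{0.85\linewidth}\it
For any $c$, we can find a heaviest stable set, and a cheapest clique
cover with at most $n^2$ cliques, using a number of steps and weights
that are bounded by a polynomial in $n+c(V)$.
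\end{minipage}
\end{equation}

For $j=b,b-1,\ldots,0$, let $w_j=\lfloor w/2^j\rfloor$.  We compute a
heaviest stable set for $w_j$, and a cheapest clique cover of $w_j$
with at most $(b-j)n^2$ cliques.  There is nothing to do for $w_b=0$.
Suppose that $w_{j+1}=\sum_i\lambda_i\one_{K_i}$ is the cover already
found.  Then $w_j=2w_{j+1}+e$, where $e$ takes values in $\{0,1\}$.
Put
\[
\mu_i=\min\{2\lambda_i,\,n+1\},\qquad c=e+\sum_i\mu_i\one_{K_i},
\]
so that
\begin{equation}\label{dec}
w_j=c+\sum_i(2\lambda_i-\mu_i)\one_{K_i}.
\end{equation}
We have $c(V)=O(bn^4)$.  Use~(\ref{cover}) to find a heaviest stable
set $S$ for $c$ and a cheapest clique cover of $c$.  We claim that:
\begin{equation}\label{meet}
\mbox{\it $S$ meets every clique $K_i$ such that $\mu_i<2\lambda_i$.}
\end{equation}
A heaviest stable set for $w_{j+1}$ meets all the cliques $K_i$, so
$c(S)\ge\sum_i\mu_i$.  If $S$ missed a clique $K_h$ with
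$\mu_h<2\lambda_h$, then $\mu_h=n+1$, and we would have
$c(S)\le n+\sum_i\mu_i-(n+1)$, a contradiction.  So~(\ref{meet})
holds.

Substituting the cover of $c$ into~(\ref{dec}) gives a clique cover of
$w_j$ of cost $c(S)+\sum_i(2\lambda_i-\mu_i)$.  By~(\ref{dec})
and~(\ref{meet}), this cost equals $w_j(S)$.  Hence both $S$ and the
cover are optimal for $w_j$, and at most $n^2$ cliques have been
added.  At $j=0$ we have solved $(G,w)$.  Every weight function passed
to the procedure is either at most $w$ or of total weight polynomial
in $n+b$.  $\Box$

\medskip

\emph{Proof of Theorem~\ref{depth}.}  The depth $d$ can be found with
Lemma~\ref{rec}.  By Theorem~\ref{one}, it suffices to describe, by
induction on $d$, a procedure $A_d$ that finds a heaviest clique in
any weighted graph $G\in\D_d$.  Since $\D_d$ is closed under
complementation, $A_d$ will also find heaviest stable sets.

Let $d=0$.  If $G$ has no antihole, apply Lemma~\ref{acprt} to
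$\overline G$.  Otherwise $G$ has no hole, and Lemma~\ref{acprt} is a
procedure for heaviest cliques of $\overline G$.  Then
Theorem~\ref{one}, applied to $\overline G$, gives a heaviest clique
of $G$.

Let $d\ge1$.  If $X$ is a homogeneous set and $x\in X$, first find a
heaviest clique $Q$ of $G[X]$.  Give weight $w(Q)$ to $x$, find a
heaviest clique of $G-(X-\{x\})$, and replace $x$ by $Q$ if $x$ occurs
in that clique.  This reduces the problem to one computation in each
factor, and it does not increase the total weight.

So let $H$ be a factor.  Using Lemma~\ref{rec}, compute
\[
L=\{v\in V(H)\mid H[N_H(v)]\in\D_{d-1}\},\qquad R=V(H)-L .
\]
For each $v\in L$, run $A_{d-1}$ on $H[N_H(v)]$ and add $v$ to the
result.  This gives a heaviest clique among those that meet $L$.

The remaining cliques lie in $R$, which we may assume to be non-empty.
For each $v\in R$, the graph $H[M_H(v)\cap R]$ is in $\D_{d-1}$,
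by~(\ref{def}).  Given any weight function on $R$, we can use
$A_{d-1}$ to find a heaviest stable set in this graph, add $v$ to it,
and keep the best result over all $v\in R$.  This is a procedure for
heaviest stable sets of $H[R]$, that is, for heaviest cliques of its
complement.  Theorem~\ref{one}, applied to that complement, now gives
a heaviest clique of $H[R]$.  The heaviest of the cliques found is a
heaviest clique of $H$.

To bound the running time, let $n$ and $b$ refer to the original
input.  We may assume that $p$ is increasing.  Choose $B=O(n+b)$ such
that $B\ge b$ and $p(n+B)<2^B$.  By the last sentence of
Theorem~\ref{one}, the total weight is less than $2^B$ in every call,
at every level of the recursion.  So a call of $A_i$ with $i\ge1$
makes $(n+b)^{O(1)}$ calls of $A_{i-1}$, with an exponent that does
not depend on $i$.  Apart from its recursive calls, each call takes
time $(n+b)^{O(1)}+n^{O(d+1)}$.  The total time is therefore
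$(n+b)^{O(d+1)}$.  $\Box$

\medskip

Theorem~\ref{one} applies equally when the first procedure comes from
elsewhere.  For example, heaviest stable sets can be found
combinatorially in polynomial time in fork-free graphs~\cite{LM} and
in $P_6$-free graphs~\cite{GKPP}.  Applying Theorem~\ref{one} to the
complement, we can solve $(G,w)$ combinatorially in polynomial time
for the Berge graphs in these two classes as well.

\begin{thebibliography}{99}
\small

\bibitem{ACDV} T.~Abrishami, M.~Chudnovsky, C.~Dibek,
K.~Vu\v{s}kovi\'c.  Submodular functions and perfect graphs.
\emph{Math. Oper. Res.} 50 (2025).

\bibitem{ACPRT} T.~Abrishami, M.~Chudnovsky, M.~Pilipczuk,
P.~Rz\k{a}\.zewski, S.~Thomass\'e.  Induced subgraphs of bounded
treewidth and the container method.  \emph{SIAM J. Comput.} 53 (2024).

\bibitem{AKT} A.A.~Ahmadi, P.K.~Kothari, Y.~Tang.  A polynomial-time
algorithm for coloring perfect graphs based on walk counting.
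arXiv:2607.09309.

\bibitem{CLSS} M.~Chudnovsky, A.~Lagoutte, P.~Seymour, S.~Spirkl.
Colouring perfect graphs with bounded clique number.
\emph{J. Combin. Theory B} 122 (2017).

\bibitem{CLMTV} M.~Chudnovsky, I.~Lo, F.~Maffray, N.~Trotignon,
K.~Vu\v{s}kovi\'c.  Coloring square-free Berge graphs.
\emph{J. Combin. Theory B} 135 (2019).

\bibitem{CRST} M.~Chudnovsky, N.~Robertson, P.~Seymour, R.~Thomas.
The strong perfect graph theorem.  \emph{Ann. of Math.} 164 (2006).

\bibitem{CTTV} M.~Chudnovsky, N.~Trotignon, T.~Trunck,
K.~Vu\v{s}kovi\'c.  Coloring perfect graphs with no balanced
skew-partitions.  \emph{J. Combin. Theory B} 115 (2015).

\bibitem{EFKR} H.~Everett, C.M.H.~de Figueiredo, S.~Klein, B.~Reed.
The perfection and recognition of bull-reducible Berge graphs.
\emph{RAIRO Theor. Inform. Appl.} 39 (2005).

\bibitem{FM} C.M.H.~de Figueiredo, F.~Maffray.  Optimizing bull-free
perfect graphs.  \emph{SIAM J. Discrete Math.} 18 (2004).

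\bibitem{FMV} C.M.H.~de Figueiredo, F.~Maffray, C.~Villela Maciel.
Transitive orientations in bull-reducible Berge graphs.
arXiv:0810.4522.

\bibitem{Gab} H.N.~Gabow.  Scaling algorithms for network problems.
\emph{J. Comput. System Sci.} 31 (1985).

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, A.~Schrijver.  Polynomial
algorithms for perfect graphs.  \emph{Ann. Discrete Math.} 21 (1984).

\bibitem{GKPP} A.~Grzesik, T.~Klimo\v{s}ov\'a, M.~Pilipczuk,
M.~Pilipczuk.  Polynomial-time algorithm for maximum weight
independent set on $P_6$-free graphs.  \emph{ACM Trans. Algorithms} 18
(2022).

\bibitem{HHM} R.~Hayward, C.T.~Ho\`ang, F.~Maffray.  Optimizing weakly
triangulated graphs.  \emph{Graphs Combin.} 5 (1989).

\bibitem{Lov} L.~Lov\'asz.  Normal hypergraphs and the perfect graph
conjecture.  \emph{Discrete Math.} 2 (1972).

\bibitem{LM} V.V.~Lozin, M.~Milani\v{c}.  A polynomial algorithm to
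find an independent set of maximum weight in a fork-free graph.
\emph{J. Discrete Algorithms} 6 (2008).

\bibitem{MT} F.~Maffray, N.~Trotignon.  A class of perfectly
contractile graphs.  \emph{J. Combin. Theory B} 96 (2006).

\bibitem{Ngu} T.H.~Nguyen.  Polynomial $\chi$-boundedness for
excluding $P_5$.  arXiv:2512.24907.

\bibitem{TE} L.~Tassiulas, A.~Ephremides.  Stability properties of
constrained queueing systems and scheduling policies for maximum
throughput in multihop radio networks.  \emph{IEEE Trans. Automat.
Control} 37 (1992).

\bibitem{Yan} M.~Yannakakis.  Expressing combinatorial optimization
problems by linear programs.  \emph{J. Comput. System Sci.} 43 (1991).

\end{thebibliography}

\end{document}
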